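\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, enumitem, fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*, label=(\arabic*)}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\covD}{\mathbf D}
\newcommand{\E}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calD}{\mathcal D}
\newcommand{\sfT}{\mathsf T}
\newcommand{\Egs}{E_{GS}}
\newcommand{\ch}{\boldsymbol\chi}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
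\newcommand{\oeps}{o_\eps(1)}
\newcommand{\pfstep}[1]{\vskip.5em \noindent {\bf #1.}}

\begin{document}

\title[]{Null concentration and soliton resolution for the $(4+1)$-dimensional Yang--Mills equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth finite energy solutions of the energy critical hyperbolic Yang--Mills equation, with no symmetry or size assumptions. We prove that energy cannot concentrate along the light cone. At a singular point, and at infinite time once the radiation is removed, all of the energy is carried by finitely many time-like rays, whose total rest mass converges. This gives a decomposition into solitons in the whole cone, outside a set of times of vanishing density. If the solitons are instantons, the decomposition holds for all times. For $SU(2)$ this covers every solution whose energy exceeds the topological minimum by less than twice the ground state energy. The main new tool is a channel of energy estimate for gauge fields.
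\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the asymptotic behavior of large Yang--Mills waves on the Minkowski space $\R^{1+4}$, with metric $\mathbf m=\mathrm{diag}(-1,1,1,1,1)$. Let $\G$ be a compact semisimple Lie group, and fix a bi-invariant inner product on its Lie algebra $\g$. A $\g$-valued connection $A$ has covariant derivative $\covD_\alpha=\rd_\alpha+[A_\alpha,\cdot]$ and curvature $F_{\alpha\beta}=\rd_\alpha A_\beta-\rd_\beta A_\alpha+[A_\alpha,A_\beta]$. The \emph{Yang--Mills equation} is
\begin{equation}\label{ym}
\covD^\alpha F_{\alpha\beta}=0 .
\end{equation}
Its energy-momentum tensor
\[
T_{\alpha\beta}=\la F_{\alpha\gamma},F_\beta{}^\gamma\ra-\tfrac14\mathbf m_{\alpha\beta}\la F_{\gamma\delta},F^{\gamma\delta}\ra
\]
is divergence free. With $E=(F_{0j})$ and $B=(F_{jk})$, the energy in a set $U$ at time $t$ is
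\[
\E(t;U)=\int_U T_{00}\,dx=\frac12\int_U|E|^2+|B|^2\,dx .
\]
The total energy $\E$ is conserved and invariant under the scaling $A\to\lambda A(\lambda t,\lambda x)$. The equation is also invariant under gauge and Lorentz transformations.

A non-flat static solution $Q$ of finite energy is called a \emph{harmonic connection}. Its energy is at least the ground state energy $\Egs>0$. Boosting $Q$ to a velocity $|\ell|<1$ gives a \emph{soliton} $Q_\ell$, of energy $\E(Q)(1-|\ell|^2)^{-1/2}$. Splitting $B$ into its self-dual and anti-self-dual parts, we define the conserved topological charge
\[
\ch=\int_{\R^4}q\,dx,\qquad q=\tfrac12(|B^+|^2-|B^-|^2).
\]
One has $|\ch|\le\E$, with equality for the \emph{instantons}.

The large data theory of energy critical gauge fields began with the Maxwell--Klein--Gordon system. There small solutions were constructed by Krieger--Sterbenz--Tataru \cite{KST}, and global regularity for all data was proved by Oh--Tataru \cite{OT1,OT2} and by Krieger--L\"uhrmann \cite{KL}. For \eqref{ym}, the small data problem was solved by Krieger--Tataru \cite{KT}. Oh--Tataru \cite{OT3,OT4,OT5} then proved that a solution either scatters or bubbles off a soliton, which settled the threshold conjecture. Bubbling does occur \cite{KScT,RR}.

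The \emph{soliton resolution conjecture} asks for more: apart from a regular part or radiation, the solution should consist of solitons and nothing else. For \eqref{ym} this has been known only under equivariance, along a sequence of times by Jia--Kenig \cite{JK}, and for all times by the method of Jendrej--Lawrie \cite{JL}. Without symmetry, a sequential resolution was proved for the critical scalar wave equation by Duyckaerts--Jia--Kenig--Merle \cite{DJKM1}. For wave maps into spheres, Grinis \cite{Gr} resolved the energy in the interior of the cone. His result leaves open \emph{null concentration}, in which some energy approaches the singularity along the boundary of the cone. For wave maps this was ruled out in \cite{DJKM2} for energies close to that of the ground state.

In the absence of solitons, null concentration is excluded by the theory of energy dispersed solutions \cite{ST,OT1,OT3}. That theory does not apply once a soliton is present. Our first result removes this obstruction. We consider a smooth finite energy solution $A$ in one of two situations.
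\begin{enumerate}[label=(\Roman*)]
\item $A$ is defined for $0<t\le1$, and $t\to0$. After a translation and a time reflection, this describes a blow-up solution near any point of its final time slice. We set $S_t=\{|x|\le t\}$.
\item $A$ is defined for $t\ge0$, and $t\to\infty$. We set $S_t=\{|x|\le t-R(t)\}$, where $R$ is any function with $R(t)\to\infty$ and $R(t)/t\to0$.
\end{enumerate}
In both cases we write $t\to t_*$. In case (I) no energy concentrates at the origin from outside $S_t$; see \eqref{ext}. In case (II) the radiation is the part of the solution which stays at a bounded distance from the cone. Its energy is
\[
\E_{rad}=\lim_{R\to\infty}\lim_{t\to\infty}\E(t;\{|x|\ge t-R\}).
\]
Fix $\gamma_0\in(0,1)$ with $\Egs(1-\gamma_0^2)^{-1/2}>\E$, so that any soliton of energy at most $\E$ has speed less than $\gamma_0$.

\begin{theorem}[No null concentration]\label{t:null}
As $t\to t_*$ we have $\E(t;S_t\cap\{|x|\ge\gamma_0t\})\to0$.
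\end{theorem}

To describe the remaining energy we use the following notion.

\begin{definition}\label{d:res}
We say that $A$ \emph{resolves along} $t_n\to t_*$ if there are finitely many solitons $Q^j_{\ell_j}$, possibly none, with centers $x_n^j$ and scales $\lambda_n^j$, such that:
\begin{enumerate}
\item $x^j_n/t_n\to\ell_j$, $\lambda_n^j/t_n\to0$, and $\lambda_n^i/\lambda_n^j+\lambda_n^j/\lambda_n^i+|x^i_n-x^j_n|/\lambda^i_n\to\infty$ for $i\ne j$.
\item Near each point outside a finite set, the data of $\lambda^j_nA(t_n+\lambda^j_nt,x^j_n+\lambda^j_nx)$ at $t=0$ converge to those of $Q^j_{\ell_j}$ in $H^1\times L^2$, up to gauge transformations.
\item If $F^j$ is the curvature of $Q^j_{\ell_j}$ at $t=0$, then for suitable measurable $\G$-valued $g^j_n$,
\[
\Big\|F(t_n)-\sum_j Ad(g_n^j)\,(\lambda_n^j)^{-2}F^j\Big(\frac{\cdot-x_n^j}{\lambda^j_n}\Big)\Big\|_{L^2(S_{t_n})}\to0 .
\]
\end{enumerate}
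\end{definition}

\begin{theorem}[Soliton resolution]\label{t:res}
There is a number $M\ge0$ such that the following hold.
\begin{enumerate}
\item Every sequence $t_n\to t_*$ has a subsequence along which the energy distribution in $S_{t_n}$, viewed in the variable $x/t_n$, converges weakly to $\sum_i m_i(1-|\ell_i|^2)^{-1/2}\delta_{\ell_i}$. The sum is finite, each $m_i$ is a sum of energies of harmonic connections, and $\sum m_i=M$.
\item There is a set $\mathcal T$ with $t^{-1}|\mathcal T\cap[t,2t]|\to1$ as $t\to t_*$, such that every sequence $t_n\to t_*$ in $\mathcal T$ has a subsequence along which $A$ resolves, with $\sum_j\E(Q^j)=M$.
\end{enumerate}
\end{theorem}

For instantons there are no exceptional times.

\begin{theorem}[Resolution at all times]\label{t:all}
Suppose that in one of the decompositions of Theorem~\ref{t:res}(2) the $Q^j$ are all self-dual, or all anti-self-dual. Then every sequence $t_n\to t_*$ has a subsequence along which $A$ resolves. The hypothesis is satisfied if $\G=SU(2)$ and
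\begin{equation}\label{thr}
\E<|\ch|+2\Egs .
\end{equation}
\end{theorem}

For $\ch=0$, condition \eqref{thr} is the threshold of \cite{OT5}, below which there are no solitons. Theorem~\ref{t:all} gives continuous-in-time resolution below the corresponding threshold in every topological class. There is no restriction on the number of instantons.

\begin{remark}
Theorem~\ref{t:null} and Theorem~\ref{t:res}(1) hold for all energies and all times. We do not prove that the exceptional set in Theorem~\ref{t:res}(2) is empty in general. We also do not prove that the profiles and velocities are independent of the subsequence. For the scalar wave equation the profiles can depend on it \cite{CHS}.
\end{remark}

The proof of Theorem~\ref{t:null} uses the channel of energy method of Duyckaerts--Kenig--Merle \cite{DKM}. In \cite{DJKM2}, a small wave map is compared with a free wave through a pointwise gauge rotation. For \eqref{ym} the corresponding renormalization is pseudodifferential, and its symbol has no uniform regularity in the frequency variable. We use instead the fact that the symbol depends only on the \emph{direction} of the frequency. This makes the parametrix a superposition of plane waves, each of which preserves a null half-space. To reach large energies, we cover the sphere of directions by small caps and apply a Lorentz boost to each cap, which makes its energy small. The only dispersive input is therefore the small data theory.

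\subsection{Notation and Conventions}
We write $A\lesssim B$ for $A\le CB$. The symbol $\oeps$ denotes a quantity which tends to zero with $\eps$, uniformly in the time, the dyadic frequency and the solution. We let $\nabla$ be the space-time gradient and $D=\frac1i\rd_x$. The Littlewood--Paley projections $P_k$ have real radial symbols and satisfy $\sum P_k^2=1$. We write $\tilde P_k$ for fattened versions, with $\tilde P_kP_k=P_k$.

We let $C=\{|x|<t\}$, $L=(1,x/|x|)$, $\rho=(t^2-|x|^2)^{1/2}$ and $X=(t,x)/\rho$. Contraction with a vector field $Y$ is $\iota_YF$. Given a sequence $t_n$, we write $A_n=t_nA(t_nt,t_nx)$. We pass to subsequences freely.

\subsection{Structure of the paper}
Section~\ref{s:small} recalls the small energy theory, and Section~\ref{s:channel} contains the channel of energy estimate. In Section~\ref{s:mono} a monotonicity formula is used to select good times. At those times we construct the bubble tree in Section~\ref{s:tree}. The monotonicity formula and the compactness argument follow \cite{OT5}, while the vanishing of the neck energy is the counterpart of \cite{Gr}. In Section~\ref{s:rays} we show that the rest mass converges, which extends the large scale description to all times. Theorems~\ref{t:null} and \ref{t:res} are proved in Section~\ref{s:null}, and Theorem~\ref{t:all} in Section~\ref{s:all}.

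\section{Small energy solutions}\label{s:small}

An initial data set is a pair $(a,e)=(A_x,E)$ which satisfies the Gauss equation $\covD^je_j=0$. We call it \emph{regular} if all covariant derivatives of $(F_a,e)$ are in $L^2$. We use the following standard facts \cite{U1,U2,OT4}.
\begin{itemize}
\item A smooth solution is determined up to gauge by its data, in the corresponding domain of determinacy.
\item (Uhlenbeck's lemma.) Let $U$ be a ball, a spherical annulus of fixed shape, or $\R^4$. If $\|F_a\|_{L^2(U)}$ is small, there is a Coulomb gauge with $\|\rd_xa\|_{L^2(U)}+\|a\|_{L^4(U)}\lesssim\|F_a\|_{L^2(U)}$.
\item In four dimensions, $H^1$ solutions of the elliptic Yang--Mills equation are smooth up to gauge. They obey the $\eps$-regularity estimate, and their point singularities of finite energy are removable.
\end{itemize}

\subsection{The parametrix}
Fix a radial bump function $0\le a_0\le1$ which is supported in an annulus and equals one on a sufficiently large smaller annulus.

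\begin{theorem}[\cite{KT}]\label{t:KT}
Regular data of energy at most $\eps^2\ll1$ generate a global smooth solution. In the Coulomb gauge it satisfies
\begin{equation}\label{cg}
\|\nabla A_x\|_{L^\infty L^2}\lesssim\eps,\qquad\|\nabla A_0\|_{L^\infty L^2}\lesssim\eps^2 .
\end{equation}
Moreover, there are uniformly bounded $\mathrm{End}(\g)$-valued symbols $M^\pm_k(t,x,\omega)$, $\omega\in\bbS^3$, such that the left quantizations $\calO=\calO^\pm_k(t)=M^\pm_k(t,x,D/|D|)\,a_0(2^{-k}D)$ have the following properties.
\begin{enumerate}
\item For each fixed $a\in C_c^\infty(\R^4\setminus0)$,
\begin{equation}\label{unit}
\|\calO\,a(2^{-k}D)\,\calO^*-(aa_0^2)(2^{-k}D)\|_{L^2\to L^2}+2^{-k}\|\rd_t\calO\|_{L^2\to L^2}=\oeps .
\end{equation}
\item With $A^\pm=\frac12(A_x\pm(i|D|)^{-1}\rd_tA_x)(0)$,
\begin{equation}\label{par}
P_kA_x(t)=\sum_\pm\calO^\pm_k(t)e^{\pm it|D|}\calO^\pm_k(0)^*P_kA^\pm+R_k,\qquad\sum_k\|\nabla R_k\|_{L^\infty L^2}^2=\oeps\,\eps^2 .
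\end{equation}
\end{enumerate}
\end{theorem}

In the notation of \cite{KT}, $M_k^\pm$ is the rescaled symbol $Ad(O_\pm)_{<0}$, and \eqref{unit} consists of fixed time bounds from \cite[Sections 6 and 8]{KT}. Formula \eqref{par} is obtained as follows. The function $P_kA_x$ solves the paradifferential equation up to an error $O(\eps c_k)$ in the space $N$, where $c_k$ is a frequency envelope for the data \cite[Section 4]{KT}. The parametrix in \eqref{par} solves the same equation, with the same data, up to errors $\oeps c_k$ \cite[Section 6]{KT}. One then applies the linear estimate for this equation to the difference. See also \cite[Section 9]{OT3}, and \cite[Section 9]{OT1} for the abelian case.

We will use Theorem~\ref{t:KT} in half-wave form. Set
\[
\psi=2^{-1/2}(\rd_t-i|D|)A_x,\qquad\psi_k=P_k\psi,\qquad U_k(t)=\calO_k^-(t)e^{-it|D|}\calO_k^-(0)^* .
\]

\begin{lemma}\label{l:half}
We have $\|\calO\|_{L^2\to L^2}\le1+\oeps$. For $a$ as in \eqref{unit}, the commutators of $a(2^{-k}D)$ with $\calO$ and $\calO^*$ have norm $\oeps$. Furthermore,
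\begin{equation}\label{half}
\sum_k\sup_t\|\psi_k(t)-U_k(t)\psi_k(0)\|_{L^2}^2=\oeps\,\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is \eqref{unit} with $a=1$ on the support of $a_0$. For real $a$, expand $\|\calO^*af-a\calO^*f\|^2$. By \eqref{unit}, each of the four resulting terms equals $\pm\|aa_0f\|^2+\oeps\|f\|^2$, and the main terms cancel. Taking adjoints gives the commutator with $\calO$. For \eqref{half}, apply $\tilde P_k(\rd_t-i|D|)$ to \eqref{par} and commute all multipliers to the right.
\end{proof}

\subsection{Initial data surgery}
The next lemma is a variant of the excision results in \cite{OT4}. Given $\omega_0\in\bbS^3$, let
\[
K=\overline{B}(-\omega_0,\tfrac12)+\{x:\angle(x,-\omega_0)\le1\}.
\]

\begin{lemma}\label{l:surg}
Let $(a,e)$ be a smooth data set.
\begin{enumerate}
\item Let $\vartheta>1$, and suppose that the energy in $B_{\vartheta R}$ is $\eps^2\ll_\vartheta1$. Then $(a,e)$ agrees on $B_R$, up to gauge, with regular data on $\R^4$ of energy $O_\vartheta(\eps^2)$.
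\item Let $R\ge2$, and suppose that the energy in $B_{2R}\setminus B(-\omega_0,\frac14)$ is $\eps^2\ll1$. Then $(a,e)$ agrees on $B_R\setminus K$, up to gauge, with regular data on $\R^4$ of energy $O(\eps^2)$. The energy of the new data in $\{|x|\ge R\}\setminus K$ is bounded by a constant times that of $(a,e)$ in $B_{2R}\setminus B_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (2); for (1), omit the inner cutoff. Apply Uhlenbeck's lemma on the annuli $U_1=\{\frac14<|x+\omega_0|<\frac12\}$ and $U_2=\{R<|x|<2R\}$. In these gauges, multiply $(a,e)$ by a cutoff which equals one between the annuli and vanishes beyond them. This gives a pair $(\tilde a,\tilde e)$ on $\R^4$. Its Gauss equation has errors $h_i$ compactly supported in $U_i$. Both $\|h_i\|_{L^{4/3}}$ and the $L^2(U_i)$ norm of the new curvature are $O(\|F\|_{L^2(U_i)})$. Put $\tilde a$ in the Coulomb gauge on $\R^4$, so that $\|\tilde a\|_{L^4}\lesssim\eps$.

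Let $\Gamma$ be a closed convex cone with nonempty interior. Let $\kappa$ be a smooth function of integral one on $\bbS^3$, supported in $\Gamma$. Convolution with $\kappa(x/|x|)\,x/|x|^4$ is a right inverse of the divergence. It is bounded from $L^{4/3}$ to $L^2$, and it preserves support in any closed set $K'$ with $K'+\Gamma\subset K'$. Since $\|[\tilde a^j,e'_j]\|_{L^{4/3}}\lesssim\eps\|e'\|_{L^2}$, a Neumann series solves $\covD^je'_j=h$ with the same bound and support property. The inverse has order $-1$, so $e'$ is regular when $h\in C_c^\infty$.

Apply this to $h_1$ with $K'=K$. Split $h_2$ into boundedly many pieces supported in half-spaces $\{x\cdot\omega\ge R\}$, and apply it to each piece with that half-space as $K'$. Subtracting the resulting corrections from $\tilde e$ gives the desired data.
\end{proof}

\section{The channel of energy estimate}\label{s:channel}

Here we show that an outgoing high frequency wave stays near the light cone for all later times, whatever the rest of a small solution does. Fix $\omega_0\in\bbS^3$ and $0<\theta_1<\theta_2\le\frac14$. Let $\Omega_i\subset\bbS^3\subset\R^4$ be the closed cap with center $\omega_0$ and radius $\theta_i$. Set
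\[
\calD(t)=\Big\{x\in\R^4:\max_{\omega\in\Omega_2}x\cdot\omega\ge t+\tfrac14\Big\}.
\]

\begin{proposition}\label{p:channel}
Let $A^{(n)}$ be regular solutions of energy at most $\eps^2\ll1$. Suppose that at $t=0$ the densities $T^{0\alpha}[A^{(n)}]$ converge weakly to measures whose restrictions to $\Omega_1$ are $L^\alpha\mu$. Then for any times $s_n\ge0$,
\[
\liminf_{n\to\infty}\E[A^{(n)}](s_n;\calD(s_n))\ge\mu(\Omega_1)-\oeps\,\eps^2 .
\]
The term $\oeps$ depends only on $\eps$, $\theta_1$ and $\theta_2$.
\end{proposition}

\begin{proof}
We work in the Coulomb gauge, drop the index $n$, and write $s=s_n$. Constants may depend on $\theta_1$ and $\theta_2$.

\pfstep{Step 1: Linear energies}
By \eqref{cg}, $F$ differs from $(\rd_tA_x,dA_x)$ by $O(\eps^2)$ in $L^2$. Hence
\begin{equation}\label{cons}
\sum_k\|\psi_k(t)\|^2_{L^2}=\E+O(\eps^3).
\end{equation}
Let $0\le\zeta\le1$ have a bounded Lipschitz constant. Then $\|[P_k,\zeta]\|_{L^2\to L^2}\lesssim2^{-k}$. Since $A_x$ is divergence free, we also have
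\[
\tfrac12\|\zeta P_k(\rd_tA_x,dA_x)\|^2_{L^2}=\|\zeta\psi_k\|^2_{L^2}+O(2^{-k})\|\psi_k\|^2_{L^2}.
\]
It follows that for $k_0\ge0$,
\begin{equation}\label{loc}
\int\zeta^2T_{00}\,dx\ge\sum_{k\ge k_0}\|\zeta\psi_k\|_{L^2}^2-C\eps^3-C2^{-k_0}\eps^2 .
\end{equation}

\pfstep{Step 2: The outgoing part of the data}
Let $\sigma$ be the microlocal defect measure \cite{Ge} of the sequence $\psi(0)$, on $\R^4\times\bbS^3$. For symbols $p(x,\omega)$ with compact support in $x$, it satisfies
\[
\lim_{k_0\to\infty}\lim_{n\to\infty}\sum_{k\ge k_0}\la p(x,D/|D|)\psi_k(0),\psi_k(0)\ra=\int p\,d\sigma .
\]
The projections of $\sigma$ and $\omega\sigma$ to $\R^4$ are the defect measures of the linear energy and momentum densities. These densities differ from $T^{0\alpha}$ by $O(\eps^3)$ in $L^1$, and $\Omega_1$ has Lebesgue measure zero. The hypothesis therefore gives
\[
\sigma(\Omega_1\times\bbS^3)=\mu(\Omega_1)+O(\eps^3),\qquad\int_{\Omega_1\times\bbS^3}(1-x\cdot\omega)\,d\sigma=O(\eps^3).
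\]

Let $\kappa=(\theta_2-\theta_1)/3$. Choose a cutoff $0\le\Pi(\omega)\le1$ which equals one on the cap of radius $\theta_1+\kappa$ and is supported in the cap of radius $\theta_1+2\kappa$. Choose $0\le\chi\le1$ in $C_c^\infty(\R^4)$, equal to one on $\Omega_1$, such that $y\cdot\omega\ge\frac34$ for $y\in\operatorname{supp}\chi$ and $\omega\in\Omega_2$. By Chebyshev's inequality, $\sigma(\{\chi\Pi=1\})\ge\mu(\Omega_1)-C\eps^3$. Split
\[
\psi_k(0)=\psi_k'+\psi_k'',\qquad\psi_k'=\Pi(D/|D|)\tilde P_k\big(\chi\psi_k(0)\big).
\]
Then, with $p=\chi\Pi$,
\begin{equation}\label{out}
\lim_{k_0\to\infty}\lim_{n\to\infty}\sum_{k\ge k_0}\big(\|\psi_k(0)\|^2_{L^2}-\|\psi_k''\|^2_{L^2}\big)=\int(2p-p^2)\,d\sigma\ge\mu(\Omega_1)-C\eps^3 .
\end{equation}

\pfstep{Step 3: The kernel bound}
Choose $\zeta$ supported in $\calD(s)$ and equal to one where $\max_{\Omega_2}x\cdot\omega\ge s+\frac12$. Let $\zeta'=(1-\zeta^2)^{1/2}$. We claim that for $k\ge0$, uniformly in $s$,
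\begin{equation}\label{ker}
\|\zeta'U_k(s)\psi_k'\|_{L^2}\le(\oeps+C2^{-k})\|\psi_k(0)\|_{L^2}.
\end{equation}
By Lemma~\ref{l:half} we may commute $\Pi\tilde P_k$ with $\calO_k^-(0)^*$. It remains to bound the operator with kernel
\[
\zeta'(x)\chi(y)\int M_k^-(s,x,\omega)M_k^-(0,y,\omega)^*\,\Pi(\omega)\,b(2^{-k}|\xi|)\,e^{i|\xi|((x-y)\cdot\omega-s)}\,d\xi,
\]
where $\omega=\xi/|\xi|$ and $b$ is a fixed bump function. On the support of the integrand,
\[
s-(x-y)\cdot\omega\ge h:=s+\tfrac34-x\cdot\omega\ge\tfrac14 .
\]
We integrate by parts five times in $|\xi|$. No derivative falls on the symbols $M_k^-$. So the kernel is $O(2^{-k}\chi(y)I(x))$, where $I(x)=\int\Pi(\omega)h^{-5}\,d\omega$.

Suppose first that $x/|x|\in\Omega_2$. Then $h=d+|x|-x\cdot\omega$ with $d=s+\frac34-|x|\ge\frac14$. Hence $I\lesssim d^{-5}\min\{1,(d/|x|)^{3/2}\}$, and
\[
\int I^2\,dx\lesssim\int_{1/4}^\infty r^{-7}\,dr\lesssim1 .
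\]
Suppose next that $x/|x|\notin\Omega_2$. Moving $\omega\in\operatorname{supp}\Pi$ by the angle $\kappa$ toward $x/|x|$ gives a point $\omega'\in\Omega_2$ with $x\cdot\omega'-x\cdot\omega\ge(1-\cos\kappa)|x|$. Hence $h\gtrsim1+|x|$, and again $\int I^2\,dx\lesssim1$. The Hilbert--Schmidt norm of the operator is thus $O(2^{-k})$, which proves \eqref{ker}.

\pfstep{Step 4: Conclusion}
By \eqref{half}, \eqref{ker} and the bound $\|U_k\|\le1+\oeps$,
\[
\sum_{k\ge k_0}\|\zeta'\psi_k(s)\|_{L^2}^2\le\sum_{k\ge k_0}\|\psi_k''\|_{L^2}^2+(\oeps+C2^{-k_0})\eps^2 .
\]
Similarly, $\sum_{k<k_0}\|\psi_k(s)\|_{L^2}^2\le\sum_{k<k_0}\|\psi_k(0)\|_{L^2}^2+\oeps\eps^2$. Together with \eqref{cons}, this gives
\[
\sum_{k\ge k_0}\|\psi_k(s)\|_{L^2}^2\ge\sum_{k\ge k_0}\|\psi_k(0)\|_{L^2}^2-\oeps\,\eps^2 .
\]
Subtract the first display from this one and apply \eqref{loc}. Letting $n\to\infty$ and then $k_0\to\infty$, we conclude by \eqref{out}.
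\end{proof}

\section{The monotonicity formula and good times}\label{s:mono}

From now on $A$ is a solution as in (I) or (II). The flux through $\rd C$,
\[
\calF(s,s')=\E(s';B_{s'})-\E(s;B_s),\qquad s<s',
\]
is nonnegative and tends to zero as $s,s'\to t_*$. In cases (I) and (II), respectively, we have
\begin{equation}\label{ext}
\lim_{r\to0}\sup_{0<t\le r}\E(t;\{t\le|x|\le2r\})=0,\qquad\lim_{R\to\infty}\sup_t\E(t;\{|x|\ge t+R\})=0 .
\end{equation}
The second statement is the energy inequality. For the first, the energy inequality bounds the quantity in question by $\E(s;\{s\le|x|\le s+2r\})+\calF(t,s)$ for any $s>r$. We let $r\to0$ and then $s\to0$.

Let $\rho_\tau$ and $X_\tau$ be $\rho$ and $X$ with $t$ replaced by $t+\tau$. We have $\rd_\alpha X_\beta=\rho^{-1}(\mathbf m_{\alpha\beta}+X_\alpha X_\beta)$ and $\operatorname{tr}T+T(X,X)=|\iota_XF|^2$. This gives the monotonicity formula of \cite{OT5},
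\begin{equation}\label{div}
\rd_\alpha(T^{\alpha\beta}X_\beta)=\rho^{-1}|\iota_XF|^2,
\end{equation}
and likewise for $X_\tau$. Let $\calM_\tau(t)=\int_{B_t}T(X_\tau,\rd_t)\,dx$. On $\rd C$ and for $t\ge\tau$ we have $T(X_\tau,L)\lesssim(t/\tau)^{1/2}T(\rd_t,L)$. In $\{|x|\le\gamma t\}$ we have $|X-X_\tau|\lesssim_\gamma\tau/t$. Integrating \eqref{div}, we obtain for $\tau\le s<s'$ and $\gamma<1$,
\begin{equation}\label{mor}
\calM_\tau(s')+c_\gamma\int_s^{s'}\!\!\int_{|x|\le\gamma t}|\iota_XF|^2\,\frac{dx\,dt}t\le\calM_\tau(s)+C\Big(\frac{s'}\tau\Big)^{1/2}\calF(s,s')+C\Big(\frac\tau s\Big)^2\E .
\end{equation}

To work on a single time slice we also need to control $\iota_XF$ at small scales. For $j\ge2$ let $\gamma_j=1-1/j$. Choose $\eps_j$ so that $4\eps_j^2\le\Egs$ and so that Lemma~\ref{l:comp} below applies with $\gamma=(1+\gamma_j)/2$ and energy $\eps_j^2$. Define the \emph{concentration radius}
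\[
r_j(t,x)=\max\{r\le t/(10j):\E(t;B(x,r))\le\eps_j^2\}.
\]
It is positive and $1$-Lipschitz in $x$. By the energy inequality it is also $1$-Lipschitz in $t$. Set
\[
d_j(t,x)=\frac1{r_j(t,x)}\int_{|s-t|\le r_j(t,x)/4}|\iota_XF(s,x)|^2\,ds,
\]
\[
\Theta_j(t)=\int_{t/j}^{jt}\int_{|x|\le\gamma_js}|\iota_XF|^2\,\frac{dx\,ds}s+\int_{|x|\le\gamma_jt}d_j(t,x)\,dx,\qquad\Theta=\sum_j2^{-j}\min\{1,\Theta_j\}.
\]
(In case (I), put $\Theta_j(t)=1$ if $jt>1$.) A sequence $t_n\to t_*$ is called \emph{good} if $\Theta(t_n)\to0$. It is called \emph{weakly good} if $\iota_XF[A_n]\to0$ in $L^2_{loc}(C)$.

\begin{lemma}\label{l:good}
\begin{enumerate}
\item If $t_n$ is weakly good, then $\int_1^2\Theta(st_n)\,ds\to0$.
\item If the intervals $[s_n,K_ns_n]$ tend to $t_*$ and $K_n\to\infty$, then they contain a good sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(s,x)$. The times $t$ with $|s-t|\le r_j(t,x)/4$ form a set of measure $O(r_j(s,x))$, on which $r_j(t,x)\sim r_j(s,x)$. By Fubini's theorem, the integral of $\Theta_j$ over $[t,2t]$ with respect to $dt/t$ is therefore bounded by a constant times the integral of $|\iota_XF|^2/t$ over a fixed compact subset of the rescaled cone. This proves (1).

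For (2), decrease $K_n$ so that $K_n^{1/2}\calF(s_n,K_ns_n)\to0$. By \eqref{mor} with $\tau=s_n$, the double integral in \eqref{mor} is then $O_\gamma(\E)$. Hence the logarithmic average of each $\min\{1,\Theta_j\}$ over the interval tends to zero.
\end{proof}

\section{The bubble tree}\label{s:tree}

The goal of this section is the following result.

\begin{proposition}\label{p:tree}
Let $t_n$ be good. Along a subsequence, the properties in Definition~\ref{d:res} hold with $S_{t_n}$ replaced by $\{|x|\le\gamma t_n\}$, for every $\gamma_0\le\gamma<1$.
\end{proposition}

We begin with two lemmas. In the first, $Y=(1,y)$ is either a constant vector field, or a translate and dilate of $(1,x/t)$. We let $g_Y$ be the metric on the space of its integral curves, identified with the slice $t=0$. In the first case $g_Y^{jk}=\delta^{jk}-y^jy^k$. In the second, $g_Y$ is the hyperbolic metric in the Klein model.

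\begin{lemma}\label{l:comp}
Let $\gamma<1$ and $\mathcal Q=(-1,1)\times B_2$. Let $A^{(n)}$ be smooth solutions on $\{|t|+|x|<8\}$, with energy at most $\eps_n^2\ll_\gamma1$ at $t=0$, where $\eps_n\to\eps_\infty\ge0$. Suppose that $Y_n\to Y$ uniformly on $\mathcal Q$, with $|y|\le\gamma$, and that
\[
\|\iota_{Y_n}F^{(n)}\|_{L^2(\mathcal Q)}=o(\eps_n).
\]
Then, along a subsequence and up to gauge, $\eps_n^{-1}(A^{(n)}_x,F^{(n)})(0)$ converges in $H^1\times L^2(B_1)$ to a pair $(b,f)$. Here $\iota_Yf=0$, and $b$ solves the elliptic Yang--Mills equation for $g_Y$, with the bracket multiplied by $\eps_\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:surg}(1), we may assume that $A^{(n)}$ is a global Coulomb solution obeying \eqref{cg}. Then $b_n=A^{(n)}/\eps_n$ converges in $C_tL^2_{loc}$ to some $b\in L^\infty\dot H^1$. By the equations, $f_n=F^{(n)}/\eps_n$ is Lipschitz in $t$ with values in $\dot H^{-1}$, so it converges weakly on each slice to some $f$. The limit solves \eqref{ym} with the modified bracket, and $\iota_Yf=0$.

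Let $\beta_n=b_n-b$ and $h_n=f_n-f$, and let $\chi$ be a cutoff supported in $\mathcal Q$. Unlabeled norms below are in $L^2(\mathcal Q)$. Since $\||b|\,|\beta_n|\|\to0$, we have
\[
h_n=d\beta_n+O(\eps_n|\beta_n|^2)+o_{L^2}(1).
\]
The spatial part of $\beta_n$ is divergence free. So $d\beta_n$ controls $\rd_x\beta_n$, including the temporal component. By Sobolev's inequality, after absorbing the quadratic term,
\begin{equation}\label{coul}
\|\chi\beta_n\|_{L^2L^4}\lesssim\|\rd_x(\chi\beta_n)\|\lesssim\|\chi h_n\|+o(1).
\end{equation}
Now test the difference of the equations for $f_n$ and $f$ against $\chi^2\beta_n$. All terms containing a factor $b$, $f$ or $\nabla\chi$ tend to zero. What remains is
\[
\Big|\int\chi^2\la h_{n,\alpha\beta},h_n^{\alpha\beta}\ra\Big|\lesssim\eps_n\int\chi^2|\beta_n|^2|h_n|+o(1)\lesssim\eps_n\|\chi h_n\|^2+o(1).
\]
Since $Y$ is time-like, $|h|^2\le C_\gamma\la h_{\alpha\beta},h^{\alpha\beta}\ra+C_\gamma'|\iota_Yh|^2$ for every $2$-form $h$. As $\iota_Yh_n\to0$ and $\eps_n\ll_\gamma1$, we conclude that $\|\chi h_n\|\to0$.

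It remains to pass to the slice $t=0$. The Bianchi identity and $\iota_Yf=0$ show that $f$ is covariantly transported by the flow of $Y$. Hence $\int\varphi|f(t)|^2dx$ is continuous in $t$ for $\varphi\in C_c^\infty(B_2)$. The corresponding quantities for $f_n$ are uniformly Lipschitz, by local energy conservation, so they converge at every $t$. Thus $f_n(0)\to f(0)$ strongly. The fixed time version of \eqref{coul} then gives the $H^1$ convergence of $b_{n,x}(0)$.

Finally, use the transport equation and $\iota_Yf=0$ to eliminate $\covD_tf$ and $f_{0j}$ from \eqref{ym}. This gives the elliptic equation for almost every $t$, and by continuity for $t=0$.
\end{proof}

The second lemma is a form of the nonexistence of self-similar solutions \cite{OT5}. We give a short proof by logarithmic convexity \cite{AN}.

\begin{lemma}\label{l:ss}
Let $a$ be a smooth Yang--Mills connection for the Klein metric on $B_1$, with $F_a\in L^2(B_1,dx)$. Then $a$ is flat.
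\end{lemma}

\begin{proof}
Write $|x|=1/\cosh s$. The metric is conformal to the cylinder $(0,\infty)\times\bbS^3$. In the radial gauge, set $\mathsf E=\rd_sa$, $\mathsf B=*F_{a(s)}$ and $\mathsf D=*d_{a(s)}$, which is a symmetric operator on $\bbS^3$. Then $\rd_s\mathsf E=\mathsf D\mathsf B$ and $\rd_s\mathsf B=\mathsf D\mathsf E$. So $\|\mathsf E\|^2-\|\mathsf B\|^2$ is constant, and letting $s\to\infty$ shows that it is zero.

The hypothesis gives $\int\|\mathsf E\|^2\coth s\,ds<\infty$. Hence $\Phi=\mathsf E\pm\mathsf B$ satisfies
\begin{equation}\label{ssint}
\int_0^1\|\Phi\|^2\,\frac{ds}s<\infty .
\end{equation}
By $\eps$-regularity on balls of radius $s/2$, we also get $\|\mathsf E\|_{L^\infty}\lesssim s^{-3/2}$ for small $s$.

Suppose that $\Phi(s_0)\ne0$. As long as $\Phi\neq0$, let $N=\rd_s\log\|\Phi\|=\pm\la\mathsf D\Phi,\Phi\ra/\|\Phi\|^2$. By Cauchy--Schwarz, $N'\ge-\|\rd_s\mathsf D\|\ge-Cs^{-3/2}$ for $s\le s_0$. Thus $N\le Cs^{-1/2}$, which is integrable. So $\|\Phi\|$ is bounded below on $(0,s_0]$, contradicting \eqref{ssint}.
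\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tree}]
Rescale so that $t_n=1$, and fix $j$. Write $\eps=\eps_j$, and let $r_n(x)$ and $d_n(x)$ be the functions $r_j$ and $d_j$ for $A_n$ at time $1$. Then $\int_{|x|\le\gamma_j}d_n\to0$. For $r\sim r_n(x)$ with $r\le r_n(x)$, the definition of $d_n$ gives
\begin{equation}\label{dn}
\frac1r\int_{|t-1|\le r/8}\int_{B(x,r/4)}|\iota_XF|^2\lesssim\int_{B(x,r/4)}d_n .
\end{equation}

\pfstep{Step 1: Profiles}
A \emph{frame} is a sequence $(x_n,\lambda_n)$ with $x_n\to\ell$, $|\ell|<\gamma_j$ and $r_n(x_n)\le\lambda_n\to0$. In the coordinates of a frame, $r_n/\lambda_n$ converges locally uniformly. Each zero of the limit attracts energy at least $\eps^2$, so the zero set $Z$ is finite. Away from $Z$, \eqref{dn} allows us to apply Lemma~\ref{l:comp} with $\eps_n=\eps$ and $Y=(1,\ell)$.

The transition maps between the local gauges are bounded in $H^2$, so they converge, and the local limits form a connection on $\R^4\setminus Z$. After its singularities are removed, it is flat or it is the data of a soliton of velocity $\ell$. We call it the \emph{profile} of the frame.

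The same argument applies in the original coordinates, on $\{|x|<\gamma_j\}$ and with $Y=(1,x/t)$. We refer to this as the \emph{initial frame}.

\pfstep{Step 2: Concentration points}
Let $z\in Z$, in any frame, and let $m$ be the energy which concentrates at $z$. Minimize $r_n$ over a small closed ball around $z$. The minimum point and the minimum value define a frame without concentration points, whose profile is not flat. Hence $m\ge\Egs\ge4\eps^2$.

In particular, the number of concentration points in the initial frame is bounded independently of $j$. Letting $j\to\infty$, the limit in the initial frame is a Yang--Mills connection for the Klein metric on all of $B_1$, with finite energy. By Lemma~\ref{l:ss} it is flat. So no energy remains in compact subsets of $B_1$ away from the concentration points. We now fix $j$ so large that all of these points lie in $\{|x|<\gamma_j\}$.

\pfstep{Step 3: The next frame}
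Let $z$ and $m$ be as in Step 2. Use the coordinates of the given frame, and let $\eta=\eps^2/4$. Choose $\delta$ so small that the limiting energy in $\overline B(z,2\delta)$ is less than $m+\eta$. Let $B(x_n',\lambda_n')$ be a smallest ball with center in $\overline B(z,\delta)$ which contains energy $m-\eta$. Then $x'_n\to z$, $\lambda_n'\to0$ and $r_n(x'_n)\le\lambda'_n$. So $(x'_n,\lambda'_n)$ is a frame.

By minimality, each concentration point of the new frame attracts energy at most $m-\eta$. The annulus $\{\lambda_n'\le|x-x_n'|\le\delta\}$ has energy less than $\eps^2$. Consequently $r_n(x)\sim|x-x_n'|$ for $2\lambda'_n\le|x-x'_n|\le\delta/2$.

\pfstep{Step 4: The neck}
We claim that for any $R_n\to\infty$ and $\delta_n\to0$, the energy in the neck $\{R_n\lambda_n'\le|x-x_n'|\le\delta_n\}$ tends to zero.

Let $E_k$ and $D_k$ be the integrals of $T_{00}$ and $d_n$ over $\{2^k\le|x-x_n'|\le2^{k+1}\}$. First, $E_k\to0$ uniformly in the neck. Otherwise some frame $(x_n',2^{k_n})$ would have a non-flat profile of energy at most $\eps^2<\Egs$.

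Next, for each $\theta>0$ there is $N$ such that, for large $n$ and all $k$ in the neck,
\begin{equation}\label{three}
E_k\le\theta\sum_{i\in\mathbb Z}2^{-|i|}E_{k+i}+N\sum_{|i|\le N}D_{k+i}.
\end{equation}
Suppose not, and take counterexamples with $n,N\to\infty$. Rescale to $k=0$ and divide the connection by $E_0^{1/2}$. By \eqref{dn}, Lemma~\ref{l:comp} applies near each point of $\R^4\setminus0$, with $\eps_n^2\sim E_0\to0$. The transition maps converge to constants, and $\R^4\setminus0$ is simply connected. The limit is therefore a nonzero $2$-form $f$ on $\R^4\setminus0$ which is closed and co-closed for the constant metric $g_Y$. Moreover,
\[
\int_{|x|\sim2^i}|f|^2\lesssim\theta^{-1}2^{|i|}.
\]
In particular $\int_{B_\delta}|f|=o(\delta)$, so the equations hold across the origin. The components of $f$ are then harmonic on $\R^4$ and decay at infinity. Hence $f=0$, a contradiction.

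Summing \eqref{three} bounds the energy in the neck by $3\theta\E+o(1)$. Since $\theta$ is arbitrary, the claim follows.

\pfstep{Step 5: Conclusion}
By Step 4, $m$ is the energy of the profile of the new frame, plus the energies which concentrate at its concentration points. Each of the latter is at most $m-\eta$. Iterating Steps 3 and 4, we obtain a finite tree of frames which accounts for all of the energy.

Let the $Q^j_{\ell_j}$ be the non-flat profiles. Their speeds are less than $\gamma_0$. Properties (1) and (2) of Definition~\ref{d:res} hold by construction. For (3), exhaust each $\R^4\setminus Z$ slowly by compact sets. In the original coordinates these become disjoint regions, on which we take $g_n^j$ from the local gauges in (2). Outside these regions, both $F(t_n)$ and the rescaled profiles tend to zero in $L^2$.
\end{proof}

\section{Convergence of the rest mass}\label{s:rays}

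We now describe the weak limits of $T[A_n]$, and use this description to show that every sequence of times is weakly good.

\begin{lemma}\label{l:rays}
Let $t_n$ be weakly good. Along a subsequence, $T[A_n]$ converges weakly on $\{t>0\}$ to a measure $\sfT$, and $T^{0\alpha}[A_n]$ converges weakly on each time slice. The measure $\sfT$ is the sum of two parts.
\begin{enumerate}
\item A part supported on finitely many rays $x=t\ell_i$, with $|\ell_i|<\gamma_0$. On the $i$-th ray and at every time, the limiting masses of $T(X,\rd_t)$, $T_{00}$ and $q$ are constants $m_i$, $m_i(1-|\ell_i|^2)^{-1/2}$ and $\ch_i$. Here $m_i$ and $\ch_i$ are the total energy and charge of a nonempty finite family of harmonic connections.
\item A part $L\otimes L\,d\mu(\omega)\,dt$ on $\rd C=\{x=t\omega\}$, where $\mu$ is a measure on $\bbS^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local conservation laws make the slice integrals of $T^{0\alpha}$ and $q$ against test functions uniformly Lipschitz in $t$. This gives convergence on slices. By \eqref{ext}, $\sfT$ vanishes outside $\overline C$.

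The current $T^{\alpha\beta}X_\beta$ is a multiple of $X$, up to an error $O(|F||\iota_XF|)$. So by \eqref{div}, for $\varphi\in C_c^\infty(B_1)$ the limit of $\int\varphi(x/t)T(X,\rd_t)\,dx$ is independent of $t$. By Lemma~\ref{l:good}(1) there is a good sequence in $[t_n,2t_n]$, to which Proposition~\ref{p:tree} applies. Since $T(X,\rd_t)$ is locally comparable to $T_{00}$, the support of $\sfT$ in $C$ consists of finitely many rays. The values in (1) are those of the solitons at the good times. They are constant in time by the conservation laws, because the rays are isolated from each other and from $\rd C$.

The restriction of $\sfT$ to $\rd C$ is also divergence free. Testing with multiples of $t-|x|$ gives $\sfT(\rd_t,L)=0$ there. An orthogonal decomposition in the radial direction gives the pointwise bound
\begin{equation}\label{nullalg}
|T^{\alpha\beta}-T^{00}L^\alpha L^\beta|+|q|\lesssim T_{00}^{1/2}\,T(\rd_t,L)^{1/2}.
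\end{equation}
So the restriction is a measure times $L\otimes L$. As it is divergence free, this measure is constant along the generators of $\rd C$.
\end{proof}

We need one more classical fact. By the \L ojasiewicz--Simon inequality \cite{Si,FM}, each Yang--Mills connection on $\bbS^4$ has a neighborhood in which all Yang--Mills connections have the same energy. There are countably many bundles over $\bbS^4$, and the space of connections on each is separable. Harmonic connections on $\R^4$ extend to $\bbS^4$ by \cite{U2}. Hence the set $\Sigma$ of finite sums of their energies, including $0$, is \emph{countable}.

\begin{proposition}\label{p:mass}
Every sequence $t_n\to t_*$ is weakly good. Moreover,
\[
\calM(t):=\int_{|x|\le\gamma_0t}T(X,\rd_t)\,dx
\]
converges to a limit $M$ as $t\to t_*$.
\end{proposition}

\begin{proof}
Let $s_n<s_n'$, where $s_n$ is weakly good and $(s_n'/s_n)^{1/2}\calF(s_n,s_n')\to0$. Apply \eqref{mor} with $\tau=\delta s_n$. The null part in Lemma~\ref{l:rays} enters $\calM_\tau(s_n)$ with weight at most $\delta^{1/2}$. Hence
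\[
\calM_\tau(s_n)\le\calM(s_n)+C\delta^{1/2}+o(1),\qquad\calM_\tau(s_n')\ge\calM(s'_n)-C\delta .
\]
Letting $\delta\to0$, we obtain for each $\gamma<1$,
\begin{equation}\label{star}
\limsup_{n\to\infty}\Big(\calM(s_n')-\calM(s_n)+c_\gamma\int_{s_n}^{s_n'}\!\!\int_{|x|\le\gamma t}|\iota_XF|^2\,\frac{dx\,dt}t\Big)\le0 .
\end{equation}

By Lemma~\ref{l:good}(2), there is a monotone good sequence $\tau_n\to t_*$ in which the ratios of consecutive terms tend to infinity as slowly as we wish. We may then apply \eqref{star} to consecutive terms. It shows that, as time increases, the upward jumps of $\calM(\tau_n)$ tend to zero. The set of limit points of $\calM(\tau_n)$ is therefore an interval. By Lemma~\ref{l:rays} this interval is contained in $\Sigma$, so it is a single point $M$.

Returning to \eqref{star}, the double integral between consecutive terms tends to zero. Thus every sequence $t_n$ is weakly good. Applying \eqref{star} between $t_n$ and the two adjacent terms of $(\tau_n)$ gives $\calM(t_n)\to M$.
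\end{proof}

\section{No null concentration}\label{s:null}

Let $t_n\to t_*$ be arbitrary, and let $\mu$ be as in Lemma~\ref{l:rays}. We compare $\mu$ with the angular distribution $\nu$ of the radiation. In case (I) we put $\nu=0$.

In case (II), for each integer $R$ take the weak limit $\sfT^R$ of the rescalings of $1_{\{t-|x|\le R\}}T$. It is supported on $\rd C$. It is divergence free, because the flux through $\{t-|x|=R\}$ after time $t$ tends to zero as $t\to\infty$. As in Lemma~\ref{l:rays}, $\sfT^R=L\otimes L\,d\nu_R\,dt$, where $\nu_R\le\mu$ increases with $R$. We let $\nu=\lim\nu_R$. By \eqref{ext}, $\nu(\bbS^3)=\E_{rad}$.

\begin{proposition}\label{p:munu}
We have $\mu=\nu$.
\end{proposition}

\begin{proof}
Fix $0<\theta_1<\theta_2\le\frac14$. For $\omega_0\in\bbS^3$ and $0<r\ll1$, define new coordinates by the Lorentz boost
\[
t'-x'\cdot\omega_0=r^{-1}(t-x\cdot\omega_0),\qquad t'+x'\cdot\omega_0=r(t+x\cdot\omega_0).
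\]

\pfstep{Step 1: The solution in the new coordinates}
The new time slices reach into $\{t<0\}$ outside the cone, so we first extend $A$. Put $A$ in the temporal gauge. Let $\beta$ be the speed of the boost, and let $\beta<\beta'<1$.

In case (I), take $|x|$ small and $0<s\ll|x|$. By \eqref{ext}, the ball $B(x,\sqrt{\beta'}|x|)$ has arbitrarily small energy at time $s$. Lemma~\ref{l:surg}(1) and Theorem~\ref{t:KT} then extend $A$ to the domain of determinacy of $B(x,\beta'|x|)$. In the temporal gauge these extensions agree on overlaps. So $A$ is smooth in $\{t>-\beta|x|\}$ near the origin. In case (II) we argue in the same way, with $s=0$ and $|x|$ large.

In the new coordinates, $A$ is thus again a solution as in (I) near the origin, or as in (II) for large times. Its flux, and in case (II) its energy, are finite. This follows from the divergence theorem and the bound $T(\rd_{t'},V)\lesssim_rT(\rd_t,V)$ for future causal $V$. In particular, \eqref{ext} holds in the new coordinates.

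\pfstep{Step 2: Smallness}
Let $\theta$ and $\theta'$ be the angles between a null direction and $\omega_0$, before and after the boost. Then $\tan(\theta'/2)=r^{-1}\tan(\theta/2)$. The vector $L$ is multiplied by the Doppler factor
\[
w=\tfrac12\big(r(1+\cos\theta)+r^{-1}(1-\cos\theta)\big).
\]
So $\mu$ and $\nu$ are transformed into the push-forwards $\mu'$ and $\nu'$ of $w\mu$ and $w\nu$.

For small $r$, the rays of Lemma~\ref{l:rays} meet $\{t'=1\}$ inside $B(-\omega_0,\frac18)$. Null directions outside $B(-\omega_0,\frac14)$ have $\theta\le Cr$ and $w\le Cr$. Hence the limiting energy of $A_n$ on the slice $\{t'=1\}$, outside $B(-\omega_0,\frac14)$, is at most
\[
\eps_0^2:=Cr\,\mu(B(\omega_0,Cr))\lesssim r\E .
\]

\pfstep{Step 3: The estimate for one cap}
With $\Omega_i$ as in Section~\ref{s:channel}, we claim that
\begin{equation}\label{cap}
\mu'(\Omega_1)\le\nu'(\Omega_2)+o(1)\,\eps_0^2,
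\end{equation}
where $o(1)\to0$ as $r\to0$, uniformly in $\omega_0$. In this step we work in the new coordinates and drop the primes on them.

Fix a small $\eta>0$. We choose $s_n\to\infty$ and $R_n=4s_n$ as follows, so that the energy of $A_n$ at time $1$ in $\{2\le|x|\le2R_n\}$ is at most $\eta$ for large $n$.

In case (I), use \eqref{ext} to find $r_1$ with $\E(t;\{t\le|x|\le2r_1\})\le\eta$ for $t\le r_1$. Take $R_n=r_1/t_n$. In case (II), any choice of $s_n$ has this property by \eqref{ext}; we specify one below.

Apply Lemma~\ref{l:surg}(2) to the data of $A_n$ at time $1$, with $R=R_n$. This gives regular solutions of energy $O(\eps_0^2+\eta)$. After a time translation they satisfy the hypothesis of Proposition~\ref{p:channel}, with the measure $\mu'$.

Note that $\calD(0)$ is disjoint from $K$. The part of $\calD(s_n)$ in $\{|x|\le\frac34R_n\}$ lies in the domain of determinacy of $B_{R_n}\setminus K$. There the new solution agrees with $A_n$. The energy in the rest of $\calD(s_n)$ is at most the initial energy in $\calD(0)\cap\{|x|\ge R_n/2\}$, which is $O(\eta)$. Undoing the scaling, and writing $\tau_n=t_n(1+s_n)$, we obtain
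\[
\mu'(\Omega_1)\le\liminf_{n\to\infty}\E(\tau_n;\calD_n)+C\eta+o(1)(\eps_0^2+\eta),
\]
where
\[
\calD_n=\Big\{|x|\le t_nR_n:\max_{\omega\in\Omega_2}x\cdot\omega\ge\tau_n-t_n\Big\}.
\]

In case (I), $\tau_n\to r_1/4$ and $\calD_n\subset\{\tau_n-t_n\le|x|\le r_1\}$. Since $A$ is smooth near the time $r_1/4$, we have $\limsup\E(\tau_n;\calD_n)\le\eta$.

In case (II), fix $n$ and consider the region $\{\max_{\Omega_2}x\cdot\omega\ge t-t_n\}$. For large times it is contained in a set of the form $\{t-|x|\le R\}$ of the old coordinates. After rescaling by $t_m$ and letting $m\to\infty$, it shrinks to a closed set which meets $\overline C$ only in the generators with directions in $\Omega_2$. By \eqref{ext}, the limit superior of its average energy over $t\in[t_m,2t_m]$ is therefore at most $\nu_R'(\Omega_2)\le\nu'(\Omega_2)$. So we may choose $\tau_n\gg t_n$ with $\E(\tau_n;\calD_n)\le\nu'(\Omega_2)+\eta$.

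Letting $\eta\to0$ proves \eqref{cap} in both cases.

\pfstep{Step 4: Averaging}
We integrate \eqref{cap} over $\omega_0\in\bbS^3$. For a fixed null direction,
\[
\int w\,1_{\{\theta'\le\theta_i\}}\,d\omega_0=r^4\big(J(\theta_i)+o(1)\big)\qquad\text{as }r\to0,
\]
where $J$ is continuous and positive. Also $\int\eps_0^2\,d\omega_0\lesssim r^4\mu(\bbS^3)$. Dividing by $r^4$ and letting $r\to0$, we obtain
\[
J(\theta_1)\,\mu(\bbS^3)\le J(\theta_2)\,\nu(\bbS^3).
\]
Now let $\theta_2\to\theta_1$. Since $\nu\le\mu$, the two measures are equal.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:null} and \ref{t:res}]
By Proposition~\ref{p:mass}, Lemma~\ref{l:rays} and Proposition~\ref{p:munu} apply to every sequence $t_n\to t_*$. In case (I) we get $\mu=0$, which is Theorem~\ref{t:null}. In case (II) we get
\[
\E(t;\{|x|\ge\gamma_0t\})\to\E_{rad}.
\]
On the other hand, $\liminf\E(t;\R^4\setminus S_t)\ge\E_{rad}$, because $R(t)\to\infty$. Subtracting gives Theorem~\ref{t:null}.

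Part (1) of Theorem~\ref{t:res} now follows from Lemma~\ref{l:rays} and Proposition~\ref{p:mass}. For part (2), Lemma~\ref{l:good}(1) and Proposition~\ref{p:mass} give $\eta(t):=\int_1^2\Theta(st)\,ds\to0$. Split the time axis into dyadic intervals $[t,2t]$. On each of them, let $\mathcal T$ consist of the times at which $\Theta\le\eta(t)^{1/2}$. This set has the required density, and every sequence in it which tends to $t_*$ is good. We conclude by Proposition~\ref{p:tree} and Theorem~\ref{t:null}.
\end{proof}

\section{Resolution at all times}\label{s:all}

The remaining ingredient is a space-time form of the Bogomol'nyi bound. The charge density $q$ is the time component of a conserved current, whose spatial components are $-\la E^k,(*B)_{jk}\ra$. Subtracting this current from the energy current $T^{0\alpha}$ gives the conserved current
\begin{equation}\label{bog}
\Big(\tfrac12|E|^2+|B^-|^2,\ -2\la E^k,B^-_{jk}\ra\Big).
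\end{equation}
It is future causal, since $|\iota_vB^-|^2=\frac12|B^-|^2$ for every unit vector $v$. Applying this in the rest frame of a constant future unit time-like vector $Y$, we see that $T(Y,\rd_t)-q$ is the time component of a conserved future causal current. Moreover,
\begin{equation}\label{coerc}
|\iota_YF|^2\lesssim_YT(Y,\rd_t)-q .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:all}]
After a spatial reflection, we may assume that the $Q^j$ in the given decomposition are self-dual.

\pfstep{Step 1: Each ray saturates the Bogomol'nyi bound}
The current \eqref{bog} and its counterpart with $B^+$ are both causal. So the flux of the charge through $\rd C$ is bounded by the energy flux, and $\int_{B_t}q\,dx$ converges as $t\to t_*$. By \eqref{nullalg}, the null part in Lemma~\ref{l:rays} carries no charge. Hence $\sum_i\ch_i$ has the same value for every sequence of times. The same is true of $\sum_im_i=M$.

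For the given decomposition the two sums are equal. Since always $\ch_i\le m_i$, it follows that $\ch_i=m_i$ for every ray of every sequence.

\pfstep{Step 2: Every sequence is good}
Let $t_n\to t_*$, rescale so that $t_n=1$, and fix $j$. We use the notation $r_n$, $d_n$ of Section~\ref{s:tree}. By Proposition~\ref{p:mass}, it suffices to show that $\int_{|x|\le\gamma_j}d_n\to0$.

Let $\delta>0$ be small. Outside the balls $B(\ell_i,\delta)$ the radius $r_n$ is bounded below. So the contribution of this region tends to zero, because $t_n$ is weakly good.

In $B(\ell_i,\delta)$ we have $r_n\le2\delta$ for large $n$. Let $Y=X(1,\ell_i)$. At all points which enter the definition of $d_n$ we then have $|X-Y|\lesssim\delta$. By \eqref{coerc},
\[
|\iota_XF|^2\lesssim W:=T(Y,\rd_t)-q+\delta^2T_{00}.
\]
The function $W$ is the time component of a conserved future causal current. Hence
\[
\int_{B(x,r_n(x)/10)}d_n\lesssim\int_{B(x,r_n(x)/2)}W(1,y)\,dy .
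\]
Since $r_n$ is $1$-Lipschitz, we can cover $B(\ell_i,\delta)$ by balls as on the left, in such a way that the balls on the right have bounded overlap. Therefore
\[
\limsup_{n\to\infty}\int_{B(\ell_i,\delta)}d_n\lesssim\limsup_{n\to\infty}\int_{B(\ell_i,3\delta)}W(1,y)\,dy\le m_i-\ch_i+\delta^2\E=\delta^2\E .
\]
Letting $\delta\to0$ shows that $t_n$ is good. By Proposition~\ref{p:tree} and Theorem~\ref{t:null}, $A$ resolves along a subsequence.

\pfstep{Step 3: The threshold}
Let $\G=SU(2)$ and assume \eqref{thr}. We may take $\ch\ge0$. The density $T_{00}-q$ is nonnegative, and its integral $\E-\ch$ is less than $2\Egs$. So each profile in Theorem~\ref{t:res}(2) satisfies
\[
\E(Q^j)-\ch(Q^j)<2\Egs .
\]
This excludes anti-self-dual profiles, for which the left side equals $2\E(Q^j)$. By the gap theorem of Gursky--Kelleher--Streets \cite{GKS}, a harmonic $SU(2)$ connection $Q$ which is neither self-dual nor anti-self-dual satisfies $\E(Q)\ge|\ch(Q)|+2\Egs$. Hence every $Q^j$ is self-dual.
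\end{proof}

\end{document}
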